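\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CH}{\mathrm{CH}}

\title{Stably irrational smooth complete intersections with universally trivial $\mathrm{CH}_0$ group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $n\geq 34$ there is a smooth complex complete intersection of two quartics, of dimension $n$, which admits an integral decomposition of the diagonal and is not stably rational. These varieties are not even retract rational or $\mathbb A^1$-connected, and they can be defined over $\mathbb Q$. Thus the decomposition of the diagonal does not characterize stable rationality among Fano manifolds of Picard number one. In larger dimension, we can require in addition that all Chow groups up to any prescribed dimension be universally trivial.
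\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field $k$. One says that $\CH_0(X)$ is universally trivial when the degree map $\CH_0(X_L)\to\mathbb Z$ is bijective for all fields $L\supset k$. By \cite[Lemma 1.3]{ACTP}, this amounts to an integral decomposition of the diagonal
\begin{equation}\label{decomp}
\Delta_X=X\times o+Z\quad\text{in }\CH_n(X\times X),
\end{equation}
with $o\in X(k)$ and $Z$ not dominating the first factor. Two points of $X(L)$ are $R$-equivalent when they are joined by a chain of morphisms $\mathbb P^1_L\to X_L$, consecutive links meeting at images of $L$-points. One says that $X$ is universally $R$-trivial when $X(L)$ is a single class for all $L\supset k$; this is equivalent to $\mathbb A^1$-connectedness. We have the implications (see \cite{AM}, \cite{KS})
$$\text{stably rational}\ \Rightarrow\ \text{retract rational}\ \Rightarrow\ \text{universally $R$-trivial}\ \Rightarrow\ \CH_0\text{ universally trivial}.$$

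Since the work of Voisin \cite{Voi}, Colliot-Th\'el\`ene and Pirutka \cite{CTP} and Schreieder \cite{Sch}, the failure of (\ref{decomp}) has been the main tool for proving that a Fano manifold is not stably rational. Hotchkiss \cite{Hot} and B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ} recently established this failure for very general hypersurfaces of degree at least $4$ in all dimensions. Schreieder and Hotchkiss--Stapleton asked whether, conversely, a rationally connected variety satisfying (\ref{decomp}) must be stably rational, or at least universally $R$-trivial (see \cite[Questions 1.1 and 1.2]{FL}). Fiammengo and L\"uders \cite{FL} answered in the negative with a conic bundle over $\mathbb P^3$ and with a sevenfold, and they report an independent example of Ottem.

To our knowledge, the question remained open for Fano manifolds, and in particular for smooth complete intersections. Some of the latter are known to satisfy (\ref{decomp}), for instance almost diagonal cubics \cite{CT} and Fermat hypersurfaces of prime degree $d$ and dimension at least $2d-4$ \cite[Theorem 1.7]{FL}, but none of these is known to be stably irrational. Our main result settles the question.

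\begin{theorem}\label{main}
For every $n\geq 34$, there is a smooth complete intersection $X\subset\mathbb P^{n+2}_{\mathbb C}$ of two quartics, defined over $\mathbb Q$, which admits an integral decomposition of the diagonal and is not universally $R$-trivial. In particular, $X$ is a Fano manifold of Picard number one with universally trivial $\CH_0$ group which is neither stably rational nor retract rational.
\end{theorem}

Controlling cycles of higher dimension does not restore the converse.

\begin{theorem}\label{higher}
For every $c\geq 0$ and every $n$ large enough with respect to $c$, there is a smooth complete intersection $X\subset\mathbb P^{n+2}_{\mathbb C}$ of two quartics, defined over $\mathbb Q$, which is not universally $R$-trivial and has the following property: for all fields $L\supset\mathbb C$ and all $0\leq i\leq c$, the group $\CH_i(X_L)$ is freely generated by the class of a linear subspace.
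\end{theorem}

\begin{remark}
(1) Both theorems also hold for the very general member of the family (\ref{family}) below, for suitable numbers of variables.

(2) We do not settle the case of hypersurfaces. Our proof needs two equations: one of them produces an anisotropic quadratic form and the other an anisotropic cubic form.
\end{remark}

We use homogeneous coordinates $y_0,\dots,y_N$, $z_1,\dots,z_m$, $x_1,\dots,x_a$. Let $\mathcal L=\mathcal L(N,m,a)$ be the linear space of quartic forms
\begin{equation}\label{family}
F=G(y,z)+\sum_{i=1}^a l_i(y)\,x_i^3,
\end{equation}
where the $l_i$ are linear and $G$ is even in each of the variables $z_j$. Our varieties are of the form $X=\{F_1=F_2=0\}$ with $F_1,F_2\in\mathcal L$, so that $n=N+m+a-2$. The sign changes of the $z_j$ trivialize the Chow groups of small dimension away from $2$, and the multiplications of the $x_i$ by cube roots of unity trivialize them away from $3$. This is proved in Section 2. The argument by characters goes back to Inose and Mizukami \cite{IM} and was applied to universal $\CH_0$-triviality in \cite{FL}. Playing the two primes against each other is the strategy of \cite{CT}.

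The obstruction to $R$-triviality rests on the following condition on $(N,m,a)$.

\medskip
\noindent $(*)$ \emph{There are polynomials $u_j,b_j,h_j,G_j$ $(1\leq j\leq\rho)$, $d_1,\dots,d_m$ and $\lambda_1,\dots,\lambda_a$ in $\mathbb Z[y_1,\dots,y_N]$, with $\deg G_j\leq 4$, $\deg d_j\leq 2$, $\deg\lambda_i\leq 1$, $b_1=\lambda_1=1$ and
$$G_j=b_ju_j^2+h_ju_{j-1}\qquad(\text{where }u_0=0),$$
such that the following holds over every algebraically closed field $\kappa$ whose characteristic is zero or sufficiently large. The scheme $B=\{u_1=\dots=u_\rho=0\}\subset\mathbb A^N_\kappa$ is smooth of dimension $N-\rho>0$, and it has a component $B_0$ such that:
\begin{enumerate}
\item[(i)] some smooth projective compactification of $B_0$ carries a nonzero regular form of top degree;
\item[(ii)] the forms $Q=\sum_j b_jw_j^2+\sum_j d_jz_j^2$ and $C=\sum_i\lambda_ix_i^3$ have no nontrivial zero over $\kappa(B_0)$.
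\end{enumerate}}
\medskip

In Section 3, assuming $(*)$, we degenerate an affine open subset of $X$ to the family $\{Q=1\}\times\{C=1\}$ over $B$. A chain of rational curves starting in the generic fiber over $B_0$ cannot move in the base, by (i), and cannot reach a rational point at infinity, by (ii). This gives Theorems \ref{main} and \ref{higher}. Section 4 is devoted to the proof of $(*)$.

Degenerations of hypersurfaces of fixed degree to anisotropic quadric bundles over a nonlinear base were introduced in \cite{Hot}, and the use of widely separated weights to reach degree $4$ comes from \cite{BBPZ}. There the obstruction is an unramified cohomology class, and it rules out (\ref{decomp}); here we use the rigidity of the base instead. The observation that several obstructions can jointly prevent $R$-triviality without preventing (\ref{decomp}) is due to Fiammengo and L\"uders \cite[Theorem 1.6]{FL}.

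Throughout, $k$ is an algebraically closed field of characteristic $0$. We will use the following facts.
\begin{enumerate}
\item[(F1)] If $2a\leq N+1$, a general pair $F_1,F_2\in\mathcal L$ defines a smooth complete intersection. Indeed, $\mathcal L$ contains all $y_j^4$ and $z_j^4$, so its base locus is the linear space $\Lambda=\{y=z=0\}$, and Bertini's theorem applies outside $\Lambda$. At a point of $\Lambda$, the differential of (\ref{family}) is $\sum_i x_i^3\,dl_i$. Hence $dF_1$ and $dF_2$ are independent along $\Lambda$ when the $2a$ linear forms occurring in $F_1$ and $F_2$ are independent.
\item[(F2)] A smooth complete intersection of two quartics of dimension $n\geq 6$ is Fano, by adjunction, and has Picard group $\mathbb Z$, by the Lefschetz theorem.
\item[(F3)] If $\mathcal Z$ is proper over a discrete valuation ring with fraction field $K$ and residue field $L$, the reduction map $\mathcal Z(K)\to\mathcal Z(L)$ sends $R$-equivalent points to $R$-equivalent points (see \cite[Lemma 2.8]{FL}). No smoothness is required.
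\end{enumerate}

\section{Decomposition of the diagonal}

In this section all fields contain $k$. We compute the Chow groups of small dimension of the varieties defined by (\ref{family}). We begin with a standard lemma.

\begin{lemma}\label{fibration}
Let $V\to T$ be a morphism of schemes of finite type over a field, and let $e\geq 1$. If $\CH_i(V_\tau)[1/e]=0$ for all $i\leq c$ and all scheme points $\tau\in T$, then $\CH_i(V)[1/e]=0$ for all $i\leq c$.
\end{lemma}

\begin{proof}
Let $Z\subset V$ be integral of dimension $i\leq c$, and let $\tau$ be the image of its generic point. Then $\dim Z_\tau\leq c$, so a power of $e$ kills the class of $Z_\tau$ in $V_\tau$. Taking closures in a rational equivalence, we see that the same multiple of $Z$ is equivalent to a cycle lying over a proper closed subset of $\overline{\{\tau\}}$. We conclude by induction on the dimension of $\overline{\{\tau\}}$.
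\end{proof}

Set
$$g_1(c)=c+3,\qquad g_2(0)=5,\qquad g_2(c)=4(c+3)\ \text{ for }c\geq 1.$$

\begin{lemma}\label{lowdegree}
Let $\delta\in\{1,2\}$, and let $V\subset\mathbb A^g_L$ be defined by two polynomials of degree at most $\delta$, with $g\geq g_\delta(c)$. Then $\CH_i(V)[1/\delta]=0$ for all $i\leq c$.
\end{lemma}

\begin{proof}
If $\delta=1$, then $V$ is empty or is an affine space of dimension greater than $c$.

Let $\delta=2$. By restriction and push-forward, we may replace $L$ by an extension whose degree is a power of $2$. After a tower of quadratic extensions, a quadratic form in $g$ variables vanishes on a subspace of dimension $\lfloor g/2\rfloor$. So if $g\geq 4(c+3)$, we may assume that the quadratic parts of both equations vanish on a subspace $D$ of dimension $c+3$. The fibers of $V\to\mathbb A^g/D$ are then defined by two equations of degree at most $1$, and Lemma \ref{fibration} applies.

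It remains to treat $c=0$ and $g\geq5$. To show that the class of a closed point is killed by $4$, we may pass to its residue field and assume that the point is the origin. The linear parts of the equations vanish on a subspace of dimension $3$. On this subspace the quadratic parts define two plane conics, which have a common point over an extension of degree $1$, $2$ or $4$. Over that extension the origin lies on an affine line contained in $V$, so its class vanishes.
\end{proof}

\begin{proposition}\label{characters}
Let $(e,\delta)$ be $(3,1)$ or $(2,2)$. Let $V\subset\mathbb A^M_L$ be defined by two polynomials of degree at most $\delta$ in $\xi_1^e,\dots,\xi_M^e$, where the $\xi_j$ are the coordinates. If $M\geq e\,g_\delta(c)$, then $\CH_i(V)[1/e]=0$ for all $i\leq c$.
\end{proposition}

\begin{proof}
Put $g=g_\delta(c)$ and $A=\mathbb Z[1/e,\zeta_e]$, which is free over $\mathbb Z[1/e]$. The group $\mu_e^M$ acts on $V$, and $\CH_i(V)\otimes A$ is the direct sum of its eigenspaces. Fix a character $\chi=(\chi_1,\dots,\chi_M)\in(\mathbb Z/e)^M$. We show that its eigenspace is zero.

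Among any $e$ elements of $\mathbb Z/e$, some nonempty subfamily has sum zero. Hence there are disjoint nonempty subsets $S_1,\dots,S_g$ of $\{1,\dots,M\}$ with $\sum_{j\in S_\nu}\chi_j=0$ for each $\nu$. Let $S_0$ be the set of remaining indices. Let $H\simeq\mu_e^g$ be the subgroup whose $\nu$-th factor multiplies all coordinates indexed by $S_\nu$ by the same root of unity. As $\chi$ is trivial on $H$, the operator $\sum_{h\in H}h_*$ acts on the $\chi$-eigenspace as the unit $e^g$. It is therefore enough to show that this operator kills $\CH_i(V)[1/e]$.

Over $T=\mathbb A^{S_0}\times\prod_{\nu=1}^g\mathbb P(\mathbb A^{S_\nu})$, consider the total spaces
$$E=\bigoplus_{\nu=1}^g\mathcal O_\nu(-1),\qquad \overline E=\bigoplus_{\nu=1}^g\mathcal O_\nu(-e).$$
The natural map $\beta:E\to\mathbb A^M$ blows up the origin in each factor $\mathbb A^{S_\nu}$, $\nu\geq1$. It is proper and $H$-equivariant, and every point of $\mathbb A^M$ lifts to a point of $E$ with the same residue field. So, with $\widetilde V=\beta^{-1}(V)$, the map $\beta_*:\CH_i(\widetilde V)\to\CH_i(V)$ is surjective.

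Raising to the $e$-th power in each summand gives a finite flat map $\pi:E\to\overline E$ of degree $e^g$, which is the quotient by $H$. Each function $\xi_j^e$ descends to a function on $\overline E$ of degree at most $1$ on the fibers over $T$. Thus $\widetilde V=\pi^{-1}(\overline V)$, where every fiber of $\overline V\to T$ is defined in $\mathbb A^g$ by two equations of degree at most $\delta$. Since $\delta$ divides $e$, Lemmas \ref{fibration} and \ref{lowdegree} give $\CH_i(\overline V)[1/e]=0$.

Finally, $\sum_{h\in H}h_*Z=\pi^*\pi_*Z$ for every integral $Z\subset\widetilde V$: both cycles are $H$-invariant, are supported on the orbit of $Z$, and have the same image under $\pi_*$. Hence $\sum_h h_*$ kills $\CH_i(\widetilde V)[1/e]$, and so it kills $\CH_i(V)[1/e]$.
\end{proof}

\begin{theorem}\label{chow}
Let $X$ be a smooth complete intersection over $k$ defined by $F_1,F_2\in\mathcal L(N,m,a)$, with $a\geq 3g_1(c)$ and $m\geq 2g_2(c)$. Then for every field $L\supset k$ and every $0\leq i\leq c$, the group $\CH_i(X_L)$ is freely generated by the class of a linear subspace of $\Lambda$. In particular, $X$ admits an integral decomposition of the diagonal as soon as $a\geq 9$ and $m\geq 10$.
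\end{theorem}

\begin{proof}
Let $W=X_L\cap\{y=0\}$, and let $V$ be a fiber of the projection $X_L\setminus W\to\mathbb P^N_L$ given by $y$. It is an affine scheme with coordinates $(z,x)$.

The fibers of the projection of $V$ to the $z$-space are defined by two equations of degree at most $1$ in the $x_j^3$. By Proposition \ref{characters} and two applications of Lemma \ref{fibration}, we get $\CH_i(X_L\setminus W)[1/3]=0$. The fibers of the projection of $V$ to the $x$-space are defined by two equations of degree at most $2$ in the $z_j^2$. In the same way we get $\CH_i(X_L\setminus W)[1/2]=0$. Therefore $\CH_i(X_L\setminus W)=0$.

The equations of $W$ involve only $z$. So $W\setminus\Lambda_L$ is a vector bundle of rank $a>c$ over a closed subscheme of $\mathbb P^{m-1}_L$, and $\CH_i(W\setminus\Lambda_L)=0$. By the localization sequence, $\CH_i(\Lambda_L)\to\CH_i(X_L)$ is surjective. It is injective since a linear subspace has degree $1$.
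\end{proof}

\section{An obstruction to universal $R$-triviality}

\subsection{Rational curves through the generic point}
We need the following form of a classical fact, valid in every characteristic.

\begin{lemma}\label{rigid}
Let $\overline B$ be a smooth projective variety over an algebraically closed field $\kappa$, carrying a nonzero regular form $\omega$ of top degree. Let $L=\kappa(\overline B)$, and let $\eta\in\overline B(L)$ be the generic point. Then every morphism $\gamma:\mathbb P^1_L\to\overline B_L$ with $\gamma(0)=\eta$ is constant.
\end{lemma}

\begin{proof}
Spread $\gamma$ out to a morphism $\Gamma:B'\times\mathbb P^1\to\overline B$, where $B'\subset\overline B$ is a dense open subset and $\Gamma(b,0)=b$. Since $\mathbb P^1$ has no regular $1$-form, $\Gamma^*\omega$ is pulled back from $B'$. Restricting to $B'\times\{0\}$ gives $\Gamma^*\omega=\mathrm{pr}_1^*\omega$.

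Let $\theta$ be the coordinate of $\mathbb P^1$. The form $\Gamma^*\omega$ is nonzero, so $d\Gamma$ is generically surjective. Its contraction with $\partial_\theta$ is zero, so $d\Gamma(\partial_\theta)=0$. In characteristic $0$ this proves the lemma. In characteristic $\ell>0$ it shows that $\gamma(\theta)=\gamma'(\theta^\ell)$ for an $L$-morphism $\gamma'$ with $\gamma'(0)=\eta$, and we conclude by induction on the degree of $\gamma$.
\end{proof}

\subsection{The degeneration}
Assume $(*)$. Let $\mathcal O$ be a complete discrete valuation ring with uniformizer $t$ and fraction field $K$ of characteristic $0$, whose residue field $\kappa$ is algebraically closed and allowed in $(*)$. Put $e_j=3^{\rho-j}$.

Let $F_1',F_2'\in\mathcal L$ be arbitrary forms with coefficients in $\mathcal O$. In the chart $y_0=1$, define
\begin{equation}\label{equations}
F_1=\sum_{j=1}^\rho t^{-2e_j}G_j+\sum_{j=1}^m d_jz_j^2-1+tF_1',\qquad
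F_2=\sum_{i=1}^a\lambda_ix_i^3-1+tF_2'.
\end{equation}
By the degree bounds in $(*)$, the quartic homogenizations of $F_1$ and $F_2$ belong to $\mathcal L$. Let $X\subset\mathbb P^{n+2}_K$ be the scheme they define, and let $U=X\cap\{y_0\neq0\}$.

\begin{proposition}\label{obstruction}
There is a field $\Omega\supset\overline K$ such that $X(\Omega)$ contains two points which are not $R$-equivalent.
\end{proposition}

\begin{proof}
Introduce new variables $w_j=t^{-e_j}u_j$ for $1\leq j\leq\rho$, and put $w_0=0$. Since $e_{j-1}=3e_j$, we have
$$t^{-2e_j}G_j=b_jw_j^2+t^{e_j}h_jw_{j-1}.$$
So $U$ is the generic fiber of the affine $\mathcal O$-scheme $\mathcal Y$, with coordinates $(y,w,z,x)$, defined by
$$u_j=t^{e_j}w_j\ \ (1\leq j\leq\rho),\qquad Q-1+\sum_j t^{e_j}h_jw_{j-1}+tF_1'=0,\qquad C-1+tF_2'=0.$$
Its special fiber is
$$Y=\{(y,w,z,x):\ y\in B,\ Q(y;w,z)=1,\ C(y;x)=1\}.$$
Let $\overline{\mathcal Y}$ be the projective closure of $\mathcal Y$ over $\mathcal O$; it contains $\mathcal Y$ as an open subscheme. Let $L=\kappa(B_0)$, let $\eta\in B(L)$ be the generic point of $B_0$, and let $\Sigma\subset Y(L)$ be the set of points lying over $\eta$.

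\smallskip
\emph{Step 1: $\Sigma$ is a union of $R$-equivalence classes of $\overline{\mathcal Y}(L)$.}
Let $\gamma:\mathbb P^1_L\to\overline{\mathcal Y}_L$ be a morphism with $\gamma(0)\in\Sigma$. A neighbourhood of $0$ is mapped to $Y_L$, and its projection to $B_L$ is constant by $(*)$(i) and Lemma \ref{rigid}. Thus $\gamma$ is given by vectors $w(\theta),z(\theta),x(\theta)$ with entries in $L(\theta)$ satisfying
$$Q(\eta;w(\theta),z(\theta))=1,\qquad C(\eta;x(\theta))=1.$$
If $(w,z)$ had a pole at an $L$-point of $\mathbb P^1$, its leading coefficient there would be a nontrivial zero of $Q$ over $L$. Likewise a pole of $x$ would give a nontrivial zero of $C$ over $L$. Both are excluded by $(*)$(ii). Hence $\gamma(\mathbb P^1(L))\subset\Sigma$.

\smallskip
\emph{Step 2: a point of $\Sigma$ lifts.}
The differentials $du_j$ are independent along $B$, so $\mathcal O[y]/(u_1,\dots,u_\rho)$ is smooth over $\mathcal O$ at the generic point of $B_0$. Its completed local ring $S$ at that point is a discrete valuation ring with uniformizer $t$ and residue field $L$.

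Since $b_1=\lambda_1=1$, the set $\Sigma$ contains the point with $y=\eta$, $w_1=x_1=1$ and all other coordinates zero. At this point $\partial Q/\partial w_1=2$ and $\partial C/\partial x_1=3$, and we may assume that both are nonzero in $\kappa$. So the Jacobian matrix of the $\rho+2$ equations of $\mathcal Y$ has maximal rank there. By Hensel's lemma the point lifts to $P\in\mathcal Y(S)$.

\smallskip
\emph{Step 3: conclusion.}
Every finite extension $K'/K$ is totally ramified, so its ring of integers $\mathcal O'$ is given by an Eisenstein polynomial over $\mathcal O$. This polynomial remains Eisenstein over $S$. Hence $S'=S\otimes_{\mathcal O}\mathcal O'$ is a discrete valuation ring with residue field $L$. Let $\Omega\supset\overline K$ be the union of the fraction fields $\Omega'$ of these rings.

Fix $K'$, and let $\Sigma'\subset U(\Omega')$ be the set of points of $\mathcal Y(S')$ whose reduction lies in $\Sigma$. Let $\gamma:\mathbb P^1_{\Omega'}\to X_{\Omega'}$ be a morphism with $\gamma(0)\in\Sigma'$. Its restriction to $\gamma^{-1}(U)$ extends to a morphism $\overline\gamma:\mathbb P^1_{\Omega'}\to\overline{\mathcal Y}_{\Omega'}$. For $\theta\in\mathbb P^1(\Omega')$, the reduction of $\overline\gamma(\theta)$ lies in $\Sigma$, by (F3) and Step 1. Since $\mathcal Y$ is open in $\overline{\mathcal Y}$, it follows that $\overline\gamma(\theta)\in\Sigma'$. In particular $\overline\gamma$ maps a neighbourhood of $\theta$ to $U$, so $\gamma(\theta)=\overline\gamma(\theta)\in\Sigma'$.

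Thus $\Sigma'$ is a union of $R$-equivalence classes of $X(\Omega')$. It contains $P$. It contains no point $o\in\Lambda(K)\subset X(K)$, because $\Lambda$ is disjoint from $U$. Any chain of rational curves over $\Omega$ is defined over some $\Omega'$, so $P$ and $o$ are not $R$-equivalent in $X(\Omega)$.
\end{proof}

\subsection{Proof of the main theorems}
We will prove in Theorem \ref{star} that $(*)$ holds whenever
\begin{equation}\label{range}
N=3r+2,\qquad r\geq 5,\qquad a\leq 2r+1,\qquad m\leq\max\Big(12,\ \frac{r(r-3)}2-1\Big).
\end{equation}

\begin{proof}[Proof of Theorems \ref{main} and \ref{higher}]
With $N=3r+2$, the dimension is $n=3r+m+a$. For Theorem \ref{main}, take $a=9$, $m\in\{10,11,12\}$ and $r\geq5$; this gives every $n\geq34$. For Theorem \ref{higher}, take $a=3g_1(c)$, $2g_2(c)\leq m\leq 2g_2(c)+2$ and $r$ large; this gives every large $n$. In both cases (\ref{range}) holds and $2a\leq N+1$. By (F1), a general pair in $\mathcal L^2$ defines a smooth complete intersection, and by Theorem \ref{chow} every smooth member has the required Chow groups.

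Let $\ell$ be a large prime number, let $\mathcal O$ be the ring of Witt vectors of $\overline{\mathbb F}_\ell$, and let $t=\ell$. As $F_1',F_2'$ run through the elements of $\mathcal L$ with integer coefficients, the pairs (\ref{equations}) form a Zariski dense subset of $\mathcal L^2$. So one of them defines a smooth complete intersection $X$ over $\mathbb Q$. By Proposition \ref{obstruction}, $X_{\overline K}$ is not universally $R$-trivial. The field $\overline K$ has the cardinality of the continuum, so it is isomorphic to $\mathbb C$. Hence $X_{\mathbb C}$ is not universally $R$-trivial. Together with (F2), this proves both theorems.

For the very general member, take $\mathcal O=\mathbb C[[t]]$, and choose $F_1',F_2'$ with complex coefficients algebraically independent over $\mathbb Q$. The coefficients of (\ref{equations}) are then algebraically independent over $\mathbb Q$. Any complex pair in $\mathcal L^2$ with algebraically independent coefficients is carried to (\ref{equations}) by a field isomorphism $\mathbb C\simeq\overline K$, and Proposition \ref{obstruction} applies again.
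\end{proof}

\section{Construction of the base}

This section establishes $(*)$. The base $B$ is a hypersurface in a torus. The torus is embedded in affine space in such a way that the square of each equation, multiplied by a suitable monomial, agrees with a quartic modulo the preceding equation.

\subsection{The equations}
Let $r\geq5$. We name the $N=3r+2$ affine coordinates
$$p_1,\dots,p_{r+1},\qquad q_1,\dots,q_{r+1},\qquad s_1,\dots,s_r.$$
Put $\rho=2r+2$. For $1\leq i\leq r$, define
$$\begin{array}{lll}
u_1=p_1q_1-1, & b_1=1, & G_1=u_1^2,\\[3pt]
u_{2i}=s_i-p_ip_{i+1}, & b_{2i}=q_ip_{i+1}, & G_{2i}=p_{i+1}\,(q_is_i^2-2s_ip_{i+1}+p_ip_{i+1}^2),\\[3pt]
u_{2i+1}=p_{i+1}q_{i+1}-1, & b_{2i+1}=p_i, & G_{2i+1}=(s_iq_{i+1}-p_i)\,u_{2i+1},\\[3pt]
u_\rho=\sum_{j=1}^{r+1}(p_j+q_j)-1,\quad & b_\rho=p_1p_3,\quad & G_\rho=p_1p_3\,u_\rho^2.
\end{array}$$
All the $G_j$ have degree $4$. Expanding, one finds
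$$G_{2i}-b_{2i}u_{2i}^2=p_{i+1}^2(2s_i-p_ip_{i+1})\,u_{2i-1},\qquad
G_{2i+1}-b_{2i+1}u_{2i+1}^2=q_{i+1}u_{2i+1}\,u_{2i}.$$
So $G_j=b_ju_j^2+h_ju_{j-1}$ for all $j$, with $h_1=h_\rho=0$.

Let $\kappa$ be algebraically closed, of characteristic $0$ or greater than $2r+3$. The equations $u_1=\dots=u_{\rho-1}=0$ define the torus $\mathbb G_m^{r+1}$ with coordinates $p_j$. In it, $B$ is the hypersurface
$$f:=\sum_{j=1}^{r+1}(p_j+p_j^{-1})-1=0.$$

\begin{lemma}\label{form}
The scheme $B$ is smooth of dimension $r$, and each of its components satisfies $(*)$\textup{(i)}.
\end{lemma}

\begin{proof}
The critical points of $f$ are given by $p_j=\pm1$. The critical values are odd integers of absolute value at most $2r+3$, so they are nonzero in $\kappa$. Hence $B$ is smooth.

The Newton polytope of $f$ is the convex hull of the vectors of the standard basis and their opposites. The part of $f$ supported on a proper face is $\sum_{j\in J}p_j^{\pm1}$, with one sign for each $j\in J$, and it has no critical point in the torus. So $f$ is nondegenerate in the sense of Khovanskii \cite{Kho}. Choose a smooth projective toric compactification whose fan refines the normal fan of the polytope. By nondegeneracy, the closure $\overline B$ of $B$ meets every orbit transversally, so it is smooth.

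Since the origin is interior to the polytope, $f$ has a pole along every boundary divisor. Hence the form
$$\frac1f\,\frac{dp_1}{p_1}\wedge\dots\wedge\frac{dp_{r+1}}{p_{r+1}}$$
has a simple pole along $\overline B$ and no other pole. Its residue is a regular $r$-form on $\overline B$ which vanishes nowhere on $B$.
\end{proof}

\subsection{Anisotropy of the two forms}
Consider the field of iterated Laurent series
$$\Phi=\kappa((p_r))\cdots((p_2))((p_1)),$$
with its valuation $v:\Phi^*\to\mathbb Z^r$. The values $\varepsilon_j=v(p_j)$, $1\leq j\leq r$, form a basis of $\mathbb Z^r$.

The element $\sigma=1-\sum_{j=1}^r(p_j+p_j^{-1})$ equals $-p_1^{-1}(1+O(p_1))$. By Hensel's lemma, the equation $\xi=\sigma^{-1}(1+\xi^2)$ has a solution $\xi=-p_1+O(p_1^2)$ in $\Phi$. Then $\xi+\xi^{-1}=\sigma$, so setting $p_{r+1}=\xi$ gives a $\Phi$-point of $B$. Since $p_1,\dots,p_r$ are algebraically independent, this point lies over the generic point of a component $B_0$. We obtain an embedding $\kappa(B_0)\subset\Phi$ with $v(p_{r+1})=\varepsilon_1$.

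\begin{theorem}\label{star}
Condition $(*)$ holds for all $(N,m,a)$ satisfying (\ref{range}).
\end{theorem}

\begin{proof}
It remains to choose the $d_j$ and the $\lambda_i$, and to check $(*)$(ii). If the coefficients of a diagonal form of degree $e$ have pairwise distinct valuations modulo $e$, then the form has no nontrivial zero over $\Phi$, because its nonzero terms have pairwise distinct valuations.

Take for $\lambda_1,\dots,\lambda_a$ the first $a$ elements of the list $1,p_1,\dots,p_r,q_1,\dots,q_r$. Their valuations are among $0$ and the $\pm\varepsilon_j$, which are distinct modulo $3$. So $C$ has no nontrivial zero.

For $Q$, identify $(\mathbb Z/2)^r$ with the set of subsets of $\{1,\dots,r\}$, and view $1,\dots,r$ as the vertices of an $r$-gon. Modulo $2$, the valuation of $b_1$ is the empty set, the $b_{2i+1}$ give the $r$ vertices, the $b_{2i}$ give the $r$ edges, and $b_\rho$ gives the diagonal $\{1,3\}$. These classes are pairwise distinct.

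If $m\leq r(r-3)/2-1$, take for the $d_j$ monomials $p_ip_{i'}$ corresponding to $m$ of the other diagonals. If $m\leq12$, take instead $m$ of the twelve monomials
$$p_1p_4,\ \ p_2p_4,\ \ p_2p_5,\ \ p_3p_5,\ \ s_1p_3,\ \ s_1p_4,\ \ s_1p_5,\ \ s_2p_4,\ \ s_2p_5,\ \ s_3p_1,\ \ s_3p_5,\ \ s_4p_1.$$
Since $r\geq5$, the first four give diagonals different from $\{1,3\}$. The other eight give the triples $123$, $124$, $125$, $234$, $235$, $134$, $345$, $145$. In both cases the coefficients of $Q$ have pairwise distinct valuations modulo $2$. So $Q$ has no nontrivial zero over $\Phi$, and hence none over $\kappa(B_0)$.
\end{proof}

\end{document}
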